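\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{claim}{Claim}
\newtheorem{quest}{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\II}{\mathrm{II}}

\title{The hardest set to sweep out and sharp width-volume inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the best constant in Guth's width-volume inequality in every codimension up to a fixed fraction of the dimension: among bounded open subsets of $\R^n$ of given volume, the ball, and only the ball, has the largest $k$-width when $1\le n-k\le cn$. We also prove that the ball has the largest $2$-width among convex bodies of given volume in $\R^3$. The corresponding statement in the plane is false.
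\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the cheapest way of sweeping out a set by $k$-dimensional surfaces. The \emph{$k$-width} $W_k(U)$ of a bounded open set $U\subset\R^n$ is the infimum, over all families of relative $k$-cycles sweeping out $U$, of the largest $k$-volume of a member of the family (see \cite{Gu}). If only families of parallel $k$-planes are allowed, one obtains the \emph{linear $k$-width} $L_k(U)\ge W_k(U)$. Widths go back to Almgren, who used them to construct minimal submanifolds, and to Gromov \cite{Gro}. For the unit ball both quantities equal $\omega_k$, the volume of the unit $k$-ball (see \cite{Gro}, and \cite{Zh} for a proof).

The width-volume inequality of Guth \cite{Gu} states that
\begin{equation}\label{guth}
W_k(U)\le C(n)\,|U|^{k/n}.
\end{equation}
For $k>n/2$, Falconer \cite{Fa} had proved such a bound for $L_k(U)$ by Fourier analysis (see also \cite{OS}). Neither argument gives the best constant, and to our knowledge it has not been determined for any pair $(n,k)$ with $1\le k<n$. Let $r(U)=(|U|/\omega_n)^{1/n}$ be the radius of the ball with the volume of $U$.

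\begin{quest}\label{q1}
What is the best constant in \eqref{guth}? Is it attained by the ball, so that $W_k(U)\le\omega_k\,r(U)^k$?
\end{quest}

Sharp results are known for sections through a fixed point. For these the ball is extremal on average, by the inequalities of Busemann--Straus and Grinberg \cite{BS,Gri} and their functional form \cite{DPP}. A width, however, involves the \emph{largest} section in each direction, and its position depends on the direction. This can change the answer. The $1$-width of an equilateral triangle is its height \cite{CC}, which exceeds the diameter of the disc of the same area. So the disc is not extremal in the plane, even among convex sets, and the following case of Question \ref{q1} is already in doubt.

\begin{quest}\label{q2}
Which convex body of given volume in $\R^3$ has the largest $2$-width?
\end{quest}

The closest results we know are two. Ambrozio and Montezuma \cite{AM} proved that the round three-sphere has the largest width among conformal metrics of the same volume with positive Ricci curvature. Mazet and Mendes \cite{MM} proved a sharp bound for the boundary length of the min-max disc of a convex body, in terms of a lower bound for the curvature of the body.

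We answer Question \ref{q1} when the codimension is at most proportional to $n$, and we answer Question \ref{q2}.

\begin{theorem}\label{main}
There is an absolute constant $c>0$ such that, if $1\le n-k\le cn$, every bounded open set $U\subset\R^n$ satisfies
\begin{equation}\label{mainineq}
W_k(U)\le L_k(U)\le\omega_k\,r(U)^k .
\end{equation}
Both inequalities are equalities for a ball. The second one is strict unless $U$ is a ball up to a null set.
\end{theorem}

Thus, in this range, the ball gives the best constant in both Guth's and Falconer's theorems. No convexity, regularity or connectedness is assumed.

\begin{theorem}\label{main3}
Every bounded open convex set $K\subset\R^3$ satisfies
\begin{equation}\label{main3ineq}
W_2(K)\le\pi\,r(K)^2,
\end{equation}
with equality if and only if $K$ is a ball.
\end{theorem}

The proof also gives a sharp inequality of systolic type.

\begin{corollary}\label{cor1}
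Every smooth convex body $M\subset\R^3$ with positively curved boundary contains an embedded free boundary minimal disc of area at most $\pi r(M)^2$. The area can be taken strictly smaller unless $M$ is a ball.
\end{corollary}

Our approach comes from the solution of P\'olya's fencing problem by Esposito, Ferone, Kawohl, Nitsch and Trombetti \cite{EFKNT}, which is also a max-min problem at fixed volume. It rests on two ideas. The first is to erode the set and compare the loss of area with the change in the optimal curve. The second is to expand the family of optimal curves in a Fourier series. The first harmonic and the even harmonics drop out, and the remaining ones are controlled by the third. We use the second idea, with spherical harmonics, for Theorem \ref{main}. We use the first, with mean curvature flow as the erosion, for Theorem \ref{main3}. In return we obtain fences which work for every way of valuing the land.

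\begin{corollary}\label{cor2}
Let $U\subset\R^n$ be bounded and open, and assume that $n\ge1/c$, or that $n=3$ and $U$ is convex. There is an increasing family of subsets of $U$, each of relative perimeter at most $\omega_{n-1}r(U)^{n-1}$, which contains a set of any prescribed proportion of any absolutely continuous finite measure on $U$.
\end{corollary}

Section \ref{prel} fixes the notation and collects two estimates. In Section \ref{sec3} we prove Theorem \ref{main} in three steps. We show that a set which does at least as well as the ball is exponentially close to a ball, we compute the height and the slope of its section function at the center, and we conclude that it is a ball. Section \ref{sec4} contains the proof of Theorem \ref{main3}, whose main ingredient is a sharp inequality for minimal discs of index one. In Section \ref{last} we prove the corollaries and list the cases that remain open.

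\section{Notation and preliminaries}\label{prel}

In this section and the next, $m=n-k$ and $1\le m\le cn$. The constant $c$ will be decreased finitely many times. Note that $n\ge1/c$ is then large. The letter $C$ denotes absolute constants, and $\Lambda$ denotes positive quantities bounded by $(Cn/m)^{Cm}$. Both may change from line to line. Fixed powers of $n$ and of $C^m$ are of type $\Lambda$. For any given $\varepsilon>0$ we have $\Lambda\le e^{\varepsilon n}$ once $c$ is small.

Let $B$ be the unit ball and $S$ the unit sphere of $\R^n$. We write $\sigma$ for the uniform probability measure on $S$, and $\sigma_F$ for the one on $S\cap F$ when $F$ is a subspace. We write $dE$ for the invariant probability measure on the Grassmannian of $m$-dimensional subspaces $E$. For $h\in L^1\cap L^2(\R^n)$ put
\[
h_E(z)=\int_{E^\perp}h(z+y)\,dy\quad(z\in E),\qquad
a_h(s)=\Big(\int_S|\hat h(su)|^2\,d\sigma(u)\Big)^{1/2},
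\]
where $\hat h(\xi)=\int h(x)e^{-ix\cdot\xi}dx$. For $f^0=\chi_B/\omega_n$ we have
\begin{equation}\label{ball}
f^0_E(z)=P\,(1-|z|^2)_+^{k/2},\qquad P=\omega_k/\omega_n .
\end{equation}
Define a measure $\nu$ on $[0,\infty)$ by $\nu([0,s])=\omega_ms^m/((2\pi)^mP)$. By Stirling's formula,
\begin{equation}\label{nu}
\nu([0,s])=\Big(\frac{\theta s^2}{mn}\Big)^{m/2},\qquad C^{-1}\le\theta=\theta(n,m)\le C .
\end{equation}
In particular $\nu([0,n])\le\Lambda$. The Fourier transform of $h_E$ is the restriction of $\hat h$ to $E$. Whenever this restriction is integrable,
\begin{equation}\label{inv}
\frac{h_E(z)}{P}=\int_0^\infty\!\!\int_{S\cap E}\hat h(su)\,e^{isu\cdot z}\,d\sigma_E(u)\,d\nu(s).
\end{equation}
The following lemma is Falconer's estimate, with its dependence on the dimension made explicit.

\begin{lemma}\label{tail}
For $\tau>0$ and $j=0,1$,
\begin{equation}\label{taileq}
\int_\tau^\infty s^ja_h(s)\,d\nu\le\Lambda\,\omega_n^{1/2}\|h\|_2\Big(\frac\tau n\Big)^{m+j}\Big(\frac n{e\tau}\Big)^{n/2}.
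\end{equation}
\end{lemma}

\begin{proof}
By Plancherel's theorem and Stirling's formula,
\[
\int_0^\infty a_h^2\,s^{n-1}ds=\frac{(2\pi)^n}{n\omega_n^2}\,\omega_n\|h\|_2^2\le C\Big(\frac ne\Big)^n\omega_n\|h\|_2^2 .
\]
Since $d\nu=m\,\nu([0,n])\,n^{-m}s^{m-1}ds$ and $n-2m-2j\ge1$, the Cauchy--Schwarz inequality gives \eqref{taileq}.
\end{proof}

The average of $\sigma_E$ over $E$ is $\sigma$. By Jensen's inequality, the function $E\mapsto\int|\hat h(su)|\,d\sigma_E$ therefore has norm at most $a_h(s)$ in $L^2(dE)$. Write $\|q\|_{C^j}=\max_{i\le j}\sup|D^iq|$. Since $a_h\le\|h\|_1$, Lemma \ref{tail} and Minkowski's integral inequality show that, for almost every $E$, formula \eqref{inv} defines a $C^1$ version of $h_E$. They also show that
\begin{equation}\label{cont}
\Big(\int\|h_E\|_{C^1}^2\,dE\Big)^{1/2}\le C(n)\,(\|h\|_1+\|h\|_2).
\end{equation}
We always work with this version.

Finally, let $j_n(t)=\Gamma(n/2)(2/t)^{n/2-1}J_{n/2-1}(t)$ and $b=j_{n+2}$. Then
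\[
\int_Se^{itu_1}d\sigma=j_n(t),\qquad \widehat{f^0}(\xi)=b(|\xi|),\qquad j_n'(t)=-\frac tn\,b(t).
\]

\begin{lemma}\label{bessel}
We have
\begin{enumerate}[(a)]
\item $0<b\le1$ on $[0,n/2]$, and $b(t)\ge e^{-0.8\,t^2/n}$ on $[0,0.4n]$;
\item $|j_n(t)|\le Ce^{-0.15n}$ for $t\ge n/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The positive zeros $t_i$ of $J_{n/2}$ satisfy $t_i>n/2$ and $\sum t_i^{-2}=1/(2n+4)$, and $b(t)=\prod(1-t^2/t_i^2)$; see \cite[Ch.~XV]{Wa}. Since $\log(1-x)\ge-1.6x$ on $[0,0.64]$, we get (a). For (b), use $|J_{n/2-1}|\le1$ to obtain $|j_n(t)|\le\Gamma(n/2)(4/n)^{n/2-1}\le C\sqrt n\,(2/e)^{n/2}$, and note that $\frac12\log(e/2)>0.153$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec3}

We prove a stronger statement, which holds on average over the directions and for bounded densities.

\begin{theorem}\label{dens}
Let $1\le m\le cn$, and let $f$ satisfy $0\le f\le1/\omega_n$ and $\int f=1$. Then
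\begin{equation}\label{denseq}
\int\|f_E\|_\infty\,dE\le P,
\end{equation}
with equality if and only if $f$ is, almost everywhere, a translate of $f^0$.
\end{theorem}

To deduce Theorem \ref{main}, rescale so that $|U|=\omega_n$ and take $f=\chi_U/\omega_n$. Since $U$ is open, the function $z\mapsto\mathcal H^k(U\cap(z+E^\perp))$ is lower semicontinuous, so its supremum is its essential supremum $\omega_n\|f_E\|_\infty$. By \eqref{denseq} this number is at most $\omega_k$ for some $E$. It is smaller than $\omega_k$ for some $E$ unless $U$ is a ball up to a null set.

Theorem \ref{dens} follows from \eqref{ball} and Propositions \ref{close} and \ref{local} below. Once an origin has been chosen, we use the notation
\[
h=f-f^0,\qquad\mu=\|h\|_1,\qquad D=\int|h(x)|\min\Big\{\big||x|-1\big|,\frac1n\Big\}\,dx .
\]
Observe that $|h|\le1/\omega_n$, that $\int h=0$, and that $h\le0$ in $B$ while $h\ge0$ outside $B$. For $t\le1/n$ the shell $\{||x|-1|\le t\}$ has volume at most $6nt\,\omega_n$. With $t=\mu/(12n)$, at least half of the mass of $|h|$ lies outside this shell. Hence
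\begin{equation}\label{muD}
\frac{\mu^2}{24n}\le D\le\frac\mu n .
\end{equation}

\subsection{Reduction to a neighborhood of the ball}

\begin{proposition}\label{close}
If $\int\|f_E\|_\infty\,dE\ge P$, then the origin can be chosen so that
\begin{equation}\label{centered}
\mu\le e^{-n/200}\qquad\text{and}\qquad\int_{|x|<2}x\,h(x)\,dx=0 .
\end{equation}
\end{proposition}

\begin{proof}
For $\rho>0$ set
\[
T_f(\rho)=\iint_{|x-y|>\rho}f(x)f(y)\,dx\,dy,\qquad\delta(\rho)=T_f(\rho)-T_{f^0}(\rho).
\]
By Riesz's rearrangement inequality \cite[Theorem 3.7]{LL}, the integral of $f(x)f(y)$ over $\{|x-y|\le\rho\}$ does not decrease when $f$ is replaced by its symmetric decreasing rearrangement. By the bathtub principle \cite[Theorem 1.14]{LL}, it does not decrease when the two factors are then replaced by $f^0$, one after the other. Therefore $\delta\ge0$.

\begin{claim}\label{cl1}
We have $\int_0^3\rho\,\delta(\rho)\,d\rho\le\eta$, where $\eta=\Lambda e^{-n/50}$.
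\end{claim}

Write $a=a_f$, so that $a(s)^2=\iint j_n(s|x-y|)f(x)f(y)\,dx\,dy$. The same formula with $f^0$ gives $b(s)^2$. By Lemma \ref{bessel}(b), replacing $j_n(t)$ with $j_n(\min\{t,n/2\})$ causes an error of at most $Ce^{-0.15n}$. Writing the latter function as the integral of its derivative, we find
\begin{equation}\label{a2b2}
a(s)^2-b(s)^2\le Ce^{-0.15n}-\Delta(s),\qquad
\Delta(s)=\int_0^{n/(2s)}\frac{s^2\rho}n\,b(s\rho)\,\delta(\rho)\,d\rho\ge0 .
\end{equation}
Let $\tau=0.4n$. On $[0,\tau]$ we have $e^{-0.128n}\le b\le1$, and so
\begin{equation}\label{ab}
a\le b+\frac{a^2-b^2}{2b}\le b+Ce^{-n/50}-\frac\Delta2 .
\end{equation}
Since $\omega_n\|f\|_2^2\le1$ and $\frac12\log(0.4e)>0.04$, Lemma \ref{tail} bounds both $\int_\tau^\infty a\,d\nu$ and $\int_\tau^\infty|b|\,d\nu$ by $\Lambda e^{-0.04n}$. Moreover $\int_0^\infty b\,d\nu=1$, by \eqref{ball} and \eqref{inv} at $z=0$. The hypothesis, \eqref{inv} and \eqref{ab} now give
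\[
1\le\int_0^\infty a\,d\nu\le1+\Lambda e^{-n/50}-\frac12\int_0^\tau\Delta\,d\nu .
\]
If $s\le\sqrt{mn}$ and $\rho\le3$, then $s\rho\le0.4n$ and $b(s\rho)\ge e^{-8m}$. By \eqref{nu}, $\int_0^{\sqrt{mn}}s^2\,d\nu\ge1/\Lambda$. Claim \ref{cl1} follows. We may assume $\eta\le1/2$.

\begin{claim}\label{cl2}
For some $\bar x$ we have $\int\min\{|x-\bar x|^2,4\}f(x)\,dx\le\frac n{n+2}+C\eta$.
\end{claim}

On $[2,3]$ we have $\delta=T_f$, which is nonincreasing. Hence $T_f(3)\le\eta$, and there is a ball $A$ of radius $3$ with $\int_Af\ge1-\eta$. Also,
\[
\iint\min\{|x-y|^2,9\}f(x)f(y)\,dx\,dy=\int_0^32\rho\,T_f(\rho)\,d\rho\le\frac{2n}{n+2}+2\eta .
\]
Let $\bar x$ be the barycenter of $f\chi_A$. Since $|x-y|^2\le36$ on $A\times A$,
\[
2\int_Af\cdot\int_A|x-\bar x|^2f=\iint_{A\times A}|x-y|^2f(x)f(y)\,dx\,dy\le\frac{2n}{n+2}+29\eta ,
\]
which proves Claim \ref{cl2}.

\medskip
The function $y\mapsto\int\min\{|x-y|^2,4\}f(x)\,dx$ is of class $C^1$, is not constant, and tends to its supremum $4$ at infinity. We put the origin at one of its minimum points. The vanishing of the gradient is the second condition in \eqref{centered}. By Claim \ref{cl2} and the sign of $h$,
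\[
D\le\int h(x)\big(\min\{|x|^2,4\}-1\big)\,dx\le C\eta .
\]
Thus $\mu^2\le\Lambda e^{-n/50}$ by \eqref{muD}, and $\mu\le e^{-n/200}$ if $c$ is small.
\end{proof}

\subsection{Height and slope of the central sections}

From now on we assume \eqref{centered}, and we set $q_E=h_E/P$. We first separate low and high frequencies.

\begin{lemma}\label{split}
Let $|g|\le1/\omega_n$ and $\gamma=\|g\|_1\le e^{-n/200}$. Then $g_E/P=l_E+e_E$, where
\[
\|l_E\|_{C^2}\le\gamma^{3/4},\qquad\Big(\int\|e_E\|_{C^1}^2\,dE\Big)^{1/2}\le\gamma^{5/4}.
\]
\end{lemma}

\begin{proof}
We may assume $\gamma>0$. Split the integral in \eqref{inv} at $\tau=n\gamma^{-2/n}$, and let $l_E$ be the part with $s\le\tau$. Since $|\hat g|\le\gamma$,
\[
\|l_E\|_{C^2}\le\gamma\,\tau^2\,\nu([0,\tau])\le\Lambda\,\gamma^{1-2(m+2)/n}.
\]
Since $\omega_n\|g\|_2^2\le\gamma$, Minkowski's integral inequality and Lemma \ref{tail} give
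\[
\Big(\int\|e_E\|_{C^1}^2\,dE\Big)^{1/2}\le\int_\tau^\infty s\,a_g(s)\,d\nu\le\Lambda\,\gamma^{3/2-2(m+1)/n}.
\]
For small $c$ we have $2(m+2)/n\le1/8$ and $\Lambda\le e^{n/1600}\le\gamma^{-1/8}$.
\end{proof}

On average, the central sections are smaller than those of the ball.

\begin{lemma}\label{height}
We have $\int q_E(0)\,dE\le-mD/4$.
\end{lemma}

\begin{proof}
For $g\in C_c^\infty(\R^n)$, polar coordinates in $E^\perp$ give
\[
\frac1P\int g_E(0)\,dE=\frac kn\int g(x)\,|x|^{-m}\,dx .
\]
Both sides are continuous on $L^1\cap L^2$, by \eqref{cont} and because $2m<n$. So the identity holds for $h$. Using $\int h=0$ and the sign of $h$, we get
\[
\int q_E(0)\,dE=-\frac kn\int|h|\,\big||x|^{-m}-1\big|\,dx .
\]
It remains to note that $k\ge n/2$ and that $|t^{-m}-1|\ge\frac m2\min\{|t-1|,1/n\}$ for all $t>0$.
\end{proof}

The slope of the section function at the center measures what can be gained by moving the plane. For a smooth function $Y$ on $S$, define the vector $R_EY\in E$ by
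\[
R_EY\cdot v=\int_{S\cap E^\perp}\partial_vY\,d\sigma_{E^\perp},\qquad v\in E .
\]
This makes sense because $v$ is tangent to $S$ along $S\cap E^\perp$. Let $Y_\ell$ be the component of $Y$ of degree $\ell$ in its expansion in spherical harmonics. Norms of functions on $S$ are taken in $L^2(\sigma)$.

\begin{lemma}\label{gap}
We have $\int|R_EY|^2\,dE=\sum_\ell\lambda_\ell\|Y_\ell\|^2$, where $\lambda_\ell=0$ for even $\ell$, and
\begin{equation}\label{lambda}
\lambda_1=m,\qquad\frac{\lambda_{2j+3}}{\lambda_{2j+1}}=\frac{(2j+3)(2j+m+2)}{(2j+n-1)(2j+k)} .
\end{equation}
In particular $\lambda_\ell\le\lambda_3\le Cm/n$ for all $\ell\ne1$.
\end{lemma}

\begin{proof}
The quadratic form is invariant under $O(n)$, so by Schur's lemma it has the stated diagonal form. Let $p_\ell$ be the Gegenbauer polynomial of degree $\ell$ for $S$, normalized by $p_\ell(1)=1$. If $u,u'\in S\cap E^\perp$ and $v\in E$ is a unit vector, then $\partial_v\partial'_v\,p_\ell(u\cdot u')=p_\ell'(u\cdot u')$, where the two derivatives act on $u$ and on $u'$. Taking the trace over the harmonics of degree $\ell$ and using the addition formula, we obtain
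\[
\lambda_\ell=m\,\mathbb E\,p_\ell'(t),
\]
where $t$ is a coordinate of a uniform random point of $S^{k-1}$. This vanishes for even $\ell$. For odd degrees, with $(x)_j$ the rising factorial,
\[
p'_{2j+1}(t)=\frac{(2j+1)(2j+n-1)}{n-1}\;{}_2F_1\Big(-j,\,j+\frac n2;\,\frac{n+1}2;\,1-t^2\Big),
\]
and $\mathbb E(1-t^2)^i=(\frac{k-1}2)_i/(\frac k2)_i$. The resulting ${}_3F_2$ series is balanced, and the Pfaff--Saalsch\"utz formula \cite[Theorem 2.2.6]{AAR} gives
\[
\frac{\lambda_{2j+1}}m=\frac{(2j+1)(2j+n-1)}{n-1}\cdot\frac{(\frac12)_j(\frac{m+2}2)_j}{(\frac{n+1}2)_j(\frac k2)_j}
=\frac{(\frac32)_j(\frac{m+2}2)_j}{(\frac{n-1}2)_j(\frac k2)_j}.
\]
This is \eqref{lambda}. The ratios there are at most $1$, and $\lambda_3=3m(m+2)/((n-1)k)$.
\end{proof}

\begin{lemma}\label{slope}
We have $\int|\nabla q_E(0)|^2\,dE\le CmD$.
\end{lemma}

\begin{proof}
Write $h=g+\tilde g$, where $g$ is the restriction of $h$ to the shell $\{||x|-1|\le1/n\}$. Then $\gamma=\|\tilde g\|_1\le\min\{\mu,nD\}$. By Lemma \ref{split} and \eqref{centered},
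\begin{equation}\label{far}
P^{-2}\int|\nabla\tilde g_E(0)|^2\,dE\le4\gamma^{3/2}\le4\mu^{1/2}nD\le D .
\end{equation}

To treat $g$, set $Y(u)=n\omega_n\int_0^\infty g(tu)\,t^{k-2}\,dt$. If $g$ were smooth, polar coordinates in $E^\perp$ would give $\nabla g_E(0)/P=\frac knR_EY$. We approximate $g$ in $L^2$ by smooth functions supported in $\{1/2<|x|<2\}$. Then \eqref{cont} and Lemma \ref{gap} yield
\begin{equation}\label{near}
P^{-2}\int|\nabla g_E(0)|^2\,dE\le m\|Y_1\|^2+\frac{Cm}n\|Y\|^2 .
\end{equation}

For fixed $u$, the function $\psi(t)=n\omega_n|g(tu)|t^{n-1}$ is bounded by $en$. Hence
\[
|Y(u)|^2\le C\Big(\int\psi\,dt\Big)^2\le Cn\int\psi(t)\,|t-1|\,dt .
\]
Integrating in $u$, we get $\|Y\|^2\le CnD$.

The first harmonic is controlled by the choice of the origin. We have $\|Y_1\|^2=n|v|^2$, where, by \eqref{centered},
\[
v=\int_SY(u)\,u\,d\sigma=\int g(x)\frac{x}{|x|^{m+2}}\,dx
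=\int g(x)\,x\,\big(|x|^{-m-2}-1\big)\,dx-\int_{|x|<2}\tilde g(x)\,x\,dx .
\]
Thus $|v|\le CnD$, and \eqref{muD} gives $\|Y_1\|^2\le Cn^3D^2\le Cn^2\mu D\le D$. The lemma follows from \eqref{far} and \eqref{near}.
\end{proof}

\subsection{Maximization near the ball}

\begin{proposition}\label{local}
If \eqref{centered} holds, then
\[
\int\|f_E\|_\infty\,dE\le P\Big(1-\frac{mD}8\Big).
\]
In particular the left-hand side is less than $P$ unless $f=f^0$ almost everywhere.
\end{proposition}

\begin{proof}
Write $q_E=l_E+e_E$ as in Lemma \ref{split}, and put $G_E=|\nabla q_E(0)|$ and $N_E=\|e_E\|_{C^1}$. By \eqref{ball},
\[
X(z):=\frac{f_E(z)}P-1-q_E(0)=\big[(1-|z|^2)_+^{k/2}-1\big]+\big[q_E(z)-q_E(0)\big].
\]
Suppose first that $k|z|^2\le2$. The first bracket is then at most $-k|z|^2/4$. By Taylor's formula for $l_E$, the second is at most $(G_E+2N_E)|z|+|z|^2/2$. Therefore
\[
X(z)\le(G_E+2N_E)|z|-\frac k8|z|^2\le\frac{4G_E^2}k+4N_E^2 .
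\]
If instead $k|z|^2>2$, then
\[
X(z)\le e^{-1}-1+2\mu^{3/4}+2N_E\le2N_E-\frac12\le2N_E^2 .
\]
In both cases the bound is independent of $z$, and so
\[
\frac{\|f_E\|_\infty}P\le1+q_E(0)+\frac{4G_E^2}k+4N_E^2 .
\]
We integrate in $E$ and apply Lemmas \ref{split}, \ref{height} and \ref{slope}. Since $\mu^{5/2}\le24n\mu^{1/2}D$ by \eqref{muD}, we obtain
\[
\frac1P\int\|f_E\|_\infty\,dE\le1-\frac{mD}4+\frac{CmD}k+96\,n\,e^{-n/400}D .
\]
For small $c$ the sum of the last two terms is at most $mD/8$. Finally, $D=0$ only if $h=0$ almost everywhere.
\end{proof}

\section{Proof of Theorem \ref{main3}}\label{sec4}

We now sweep out by curved discs. Following a width along a geometric flow is an idea of Colding and Minicozzi \cite{CM}. Its combination with an index bound and Hersch's balancing argument \cite{He} is due to Marques and Neves \cite{MN}, and it is also the method of \cite{AM}. What is needed here is a sharp bound on the rate at which the width of a convex body can decrease.

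Let $\mathcal K$ be the class of compact convex bodies in $\R^3$ with smooth, positively curved boundary. For $M\in\mathcal K$, let $\mathbf n$ be the outer unit normal of $\partial M$, let $\II>0$ be its second fundamental form, and let $H=\operatorname{tr}\II$. A \emph{free boundary minimal disc} is a properly embedded minimal disc $\Sigma\subset M$ which meets $\partial M$ orthogonally. If $N$ is its unit normal and $A$ its second fundamental form, its index is that of
\[
Q(\varphi)=\int_\Sigma\big(|\nabla\varphi|^2-|A|^2\varphi^2\big)-\int_{\partial\Sigma}\II(N,N)\,\varphi^2 .
\]
Let $\mathcal A(M)$ be the infimum of the areas of such discs. We use the following known facts.

\begin{proposition}\label{HK}
Let $M\in\mathcal K$.
\begin{enumerate}[(a)]
\item There is a foliation $\{\Sigma_s\}_{s\in[-1,1]}$ of $M$, smooth for $|s|<1$, by properly embedded discs which shrink to boundary points as $s\to\pm1$, with the following properties. The leaf $\Sigma_0$ is a free boundary minimal disc of index one and area $\mathcal A(M)$, and $|\Sigma_s|\le\mathcal A(M)-\kappa s^2$ for some $\kappa=\kappa(M)>0$.
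\item Every foliation of $M$ by properly embedded discs, which is smooth except at two ends where the leaves shrink to points and their areas tend to zero, has a leaf of area at least $\mathcal A(M)$.
\end{enumerate}
\end{proposition}

Statement (a) is the optimal foliation of Haslhofer and Ketover \cite[Section 2]{HK}; for the index see also \cite{MM}. Statement (b) follows from the min-max theorem of Gr\"uter and Jost \cite{GJ}, in the form given in \cite[Theorem 2.2]{HK}. By (a), the $2$-width of the interior of $M$ is at most $\mathcal A(M)$.

\begin{proposition}\label{fourpi}
If $\Sigma\subset M\in\mathcal K$ is a free boundary minimal disc of index one, then
\[
\int_{\partial\Sigma}H\le4\pi .
\]
\end{proposition}

Equality holds for the equator of a ball. The usual test functions, namely the coordinates of a conformal map onto the unit disc, leave an error term involving $|A|^2$. We remove it by a radial correction built from the Gauss map, in the spirit of Bandle \cite{Ba} and of Barbosa and do Carmo \cite{BdC}.

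\begin{proof}
Identify $\Sigma$ conformally with the closed unit disc, with coordinate $z$. For $|p|<1$ use the coordinate $w=(z-p)/(1-\bar pz)$, and set
\[
\alpha(\rho)=\frac12\int_{\{|w|<\rho\}}|A|^2,\qquad
F_p=w\,\exp\Big(\int_{|w|}^1\frac{\alpha(t)}{2\pi t}\,dt\Big).
\]
Then $F_p$ is a Lipschitz map into $\mathbb C$, and $|F_p|=1$ on $\partial\Sigma$. The number $\alpha(1)$ does not depend on $p$.

\setcounter{claim}{0}
\begin{claim}\label{c1}
We have $2\pi\rho\,\alpha'(\rho)\ge\alpha(\rho)\,(4\pi-\alpha(\rho))$.
\end{claim}

We may assume $0<\alpha(\rho)<4\pi$. The Gauss map is then a nonconstant anticonformal map with Jacobian $|A|^2/2$. Let $L$ be the length of the image of $\{|w|=\rho\}$. By the Cauchy--Schwarz inequality, $L^2\le2\pi\rho\,\alpha'(\rho)$. Consider the sets of points of $S^2$ having at least $i$ preimages in $\{|w|<\rho\}$, for $i\ge1$. Their areas $\alpha_i$ add up to $\alpha(\rho)$, and their perimeters add up to at most $L$. The isoperimetric profile $I(x)=\sqrt{x(4\pi-x)}$ of $S^2$ is concave, hence subadditive. Thus $L\ge\sum I(\alpha_i)\ge I(\alpha(\rho))$, as claimed.

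\begin{claim}\label{c2}
For every $p$ we have $\int_\Sigma(|\nabla F_p|^2-|A|^2|F_p|^2)\le2\pi-\alpha(1)$.
\end{claim}

Write $|F_p|=\phi(|w|)$ and $y=1-\alpha/(2\pi)$, so that $\rho\phi'=y\phi$. By the conformal invariance of the Dirichlet integral, the left-hand side equals
\[
\int_0^1\Big(\frac{2\pi(1+y^2)}\rho-2\alpha'\Big)\phi^2\,d\rho .
\]
Since $(2\pi y\phi^2)'=(4\pi y^2/\rho-\alpha')\phi^2$, $\phi(0)=0$ and $\phi(1)=1$, this is
\[
2\pi y(1)+\int_0^1\Big(\frac{\alpha(4\pi-\alpha)}{2\pi\rho}-\alpha'\Big)\phi^2\,d\rho .
\]
The last integral is nonpositive by Claim \ref{c1}, and $2\pi y(1)=2\pi-\alpha(1)$.

\begin{claim}\label{c3}
Let $\varphi_1>0$ be the first eigenfunction of $Q$. For some $p$ we have $\int_\Sigma F_p\,\varphi_1=0$.
\end{claim}

We have $|dz/dw|\le4$ for $|w|\le1/2$. Hence $\alpha(\rho)\le C_\Sigma\rho^2$ on $[0,1]$, with $C_\Sigma$ independent of $p$, and
\[
1\le F_p/w\le e^{C_\Sigma(1-|w|^2)} .
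\]
If $p\to p_0$ with $|p_0|=1$, then $w\to-p_0$ at each interior point, and so $F_p\to-p_0$ boundedly. The map $p\mapsto\int F_p\varphi_1$ therefore extends continuously to the closed disc, with boundary values $-p\int\varphi_1$. By Brouwer's theorem it has a zero.

\medskip
Take $p$ as in Claim \ref{c3}. Since the index is one, $Q(\operatorname{Re}F_p)+Q(\operatorname{Im}F_p)\ge0$. By Claim \ref{c2},
\begin{equation}\label{NN}
\int_{\partial\Sigma}\II(N,N)\le2\pi-\alpha(1).
\end{equation}
The outer conormal of $\Sigma$ is $\mathbf n$. So the geodesic curvature of $\partial\Sigma$ is $\II(\mathbf t,\mathbf t)$, where $\mathbf t$ is the unit tangent. The Gauss curvature of $\Sigma$ is $-|A|^2/2$, and the Gauss--Bonnet theorem gives
\begin{equation}\label{TT}
\int_{\partial\Sigma}\II(\mathbf t,\mathbf t)=2\pi+\alpha(1).
\end{equation}
Since $H=\II(N,N)+\II(\mathbf t,\mathbf t)$, the sum of \eqref{NN} and \eqref{TT} is the assertion.
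\end{proof}

By Huisken's theorem \cite{Hu}, the mean curvature flow starting from $M\in\mathcal K$ is a smooth family $M_t\in\mathcal K$, $0\le t<T$, which shrinks to a point as $t\to T$. For a convex body $M$ with mean width $\ell(M)$, put $\beta(M)=\ell(M)/(2r(M))$. This quantity is continuous in the Hausdorff metric. By Urysohn's inequality, $\beta\ge1$, with equality only for balls (see \cite{Sc}).

\begin{proposition}\label{flow}
For every $M\in\mathcal K$,
\begin{equation}\label{floweq}
\mathcal A(M)\le4\pi T=\pi r(M)^2-4\pi\int_0^T\big(\beta(M_t)-1\big)\,dt .
\end{equation}
\end{proposition}

\begin{proof}
We have $\frac d{dt}|M_t|=-\int_{\partial M_t}H=-4\pi\ell(M_t)$, that is, $\frac d{dt}r(M_t)^2=-4\beta(M_t)$. Integration over $[0,T)$ gives the equality in \eqref{floweq}.

On a compact time interval, extend the normal motion of $\partial M_t$ to a smooth family of diffeomorphisms $\Phi_t:M\to M_t$. Then, in $C^1$,
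\[
\Psi_{t,\varepsilon}:=\Phi_{t-\varepsilon}\circ\Phi_t^{-1}=\mathrm{id}+\varepsilon V_t+O(\varepsilon^2),\qquad V_t=H\mathbf n\ \text{ on }\partial M_t .
\]
Let $\{\Sigma_s\}$ be the foliation of $M_t$ given by Proposition \ref{HK}(a). Applying Proposition \ref{HK}(b) to its image, we get
\begin{equation}\label{compare}
\mathcal A(M_{t-\varepsilon})\le\sup_s|\Psi_{t,\varepsilon}(\Sigma_s)|
\le\sup_s\Big(|\Sigma_s|+\varepsilon\int_{\Sigma_s}\operatorname{div}_{\Sigma_s}V_t\Big)+O(\varepsilon^2).
\end{equation}
This holds for both signs of $\varepsilon$, so $t\mapsto\mathcal A(M_t)$ is locally Lipschitz.

Now fix $t>0$ and let $\varepsilon\downarrow0$. Since $|\Sigma_s|\le\mathcal A(M_t)-\kappa s^2$, only the leaves with $s=O(\sqrt\varepsilon)$ contribute to the last supremum. The leaf $\Sigma_0$ is minimal and has conormal $\mathbf n$, so Proposition \ref{fourpi} gives
\[
\int_{\Sigma_0}\operatorname{div}_{\Sigma_0}V_t=\int_{\partial\Sigma_0}H\le4\pi .
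\]
By \eqref{compare}, $\mathcal A(M_{t-\varepsilon})\le\mathcal A(M_t)+4\pi\varepsilon+o(\varepsilon)$. Hence $\frac d{dt}\mathcal A(M_t)\ge-4\pi$ almost everywhere. Finally, Proposition \ref{HK}(b), applied to parallel plane sections, shows that $\mathcal A(M_t)\to0$ as $t\to T$. Therefore $\mathcal A(M)\le4\pi T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
A ball gives equality, so assume that $K$ is not a ball. Then $\beta(K)>1$. For $t>0$ let $K^t$ be the set of points of $K$ at distance greater than $2\sqrt t$ from $\partial K$. By continuity, there are $\delta,\tau>0$ such that $K^\tau\ne\emptyset$ and $\beta\ge1+\delta$ for every convex body between $K^\tau$ and $K+\tau B$.

Choose $M\in\mathcal K$ with $K\subset M\subset K+\tau B$ and $r(M)^2<r(K)^2+4\delta\tau$. A ball of radius greater than $2\sqrt\tau$ survives beyond time $\tau$ under the flow. By the comparison principle, $T>\tau$ and $K^\tau\subset M_t\subset K+\tau B$ for $0\le t\le\tau$. The $2$-width is monotone under inclusion \cite{Gu}, and so Proposition \ref{flow} yields
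\begin{equation}\label{strict}
W_2(K)\le\mathcal A(M)\le\pi r(M)^2-4\pi\delta\tau<\pi r(K)^2 .\qedhere
\end{equation}
\end{proof}

\section{Corollaries and remarks}\label{last}

\begin{proof}[Proof of Corollary \ref{cor1}]
Take the disc $\Sigma_0$ of Proposition \ref{HK}(a) and apply \eqref{floweq}. If $M$ is not a ball, then $\beta(M_t)>1$ for small $t$, and the integral in \eqref{floweq} is positive.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
If $n\ge1/c$, or if $U$ is a ball, intersect $U$ with the half-spaces bounded by the parallel hyperplanes which give \eqref{mainineq} for $k=n-1$. If $U\subset\R^3$ is convex and not a ball, take $M$ as in \eqref{strict}, and intersect $U$ with the regions $\bigcup_{s'<s}\Sigma_{s'}$ of its foliation. In both cases the sets increase from $\emptyset$ to $U$, continuously in $L^1$. The intermediate value theorem concludes the proof.
\end{proof}

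\begin{remark}
Formula \eqref{lambda} explains why the two proofs are different. The quotient $\lambda_3/\lambda_1=3(m+2)/((n-1)k)$ plays the role of the factor $1/8$ in \cite{EFKNT}. It is small in the range of Theorem \ref{main}, but it equals $9/4$ for $(n,k)=(3,2)$. The gap between translations and higher harmonics, on which Section \ref{sec3} relies, is therefore absent for planes in $\R^3$.
\end{remark}

\begin{remark}
We have not computed the constant $c$, and the one given by our proof is small. Question \ref{q1} remains open for $n-k>cn$. This includes non-convex sets in $\R^3$, and hypersurfaces in the dimensions $4\le n<1/c$. Some restriction on $(n,k)$ is necessary, as the equilateral triangle shows.
\end{remark}

\end{document}
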